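\documentclass[twoside,centertags]{amsart}
\usepackage{amssymb}
\usepackage{mathrsfs}

\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[equation]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}[1]{\mathscr{#1}}
\newcommand{\Bord}{\mathtt{Bord}}
\newcommand{\Cob}{\mathtt{Cob}}
\newcommand{\Mfd}{\mathtt{Mfd}}
\newcommand{\Disc}{\mathtt{Disc}}
\newcommand{\Cat}{\operatorname{Cat}}
\newcommand{\Map}{\operatorname{Map}}
\newcommand{\Fun}{\operatorname{Fun}}
\newcommand{\Emb}{\operatorname{Emb}}
\newcommand{\Mod}{\operatorname{Mod}}
\DeclareMathOperator*{\colim}{colim}
\newcommand{\op}{\mathrm{op}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\unit}{\mathbb{I}}
\newcommand{\To}{\longrightarrow}

\begin{document}

\title{Homotopy units in topological field theories}
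\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the inclusion of the non-compact, or positive boundary, bordism category into the whole bordism category is a homotopy epimorphism of symmetric monoidal $(\infty,n)$-categories. This holds in every dimension, for every tangential structure, and at every level of extension. Hence the space of completions of a non-compact topological field theory is empty or contractible. We also decide when a completion exists. For unextended theories, this happens exactly when all pairings are perfect.
\end{abstract}

\maketitle

\section{Introduction}

A bordism is \emph{positive} if each of its components meets the incoming boundary, and a topological field theory is \emph{non-compact} if it is defined only on positive bordisms. Such a theory lacks the disc $\varnothing\to S^{d-1}$, which is the unit of the pair of pants product. Any bordism becomes positive after removing some discs, and a product cannot have two units. This proves the following folklore statement.

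\begin{prop}\label{strict}
A topological field theory with values in an ordinary symmetric monoidal category is determined by its values on positive bordisms.
\end{prop}

Many field theories are non-compact as constructed. Examples come from string topology \cite{CG} (with time reversed), from Hochschild chains of Calabi--Yau algebras \cite{Cos,KS,BSZ}, and from non-semisimple tensor categories \cite{CGHP}. The natural target is often a higher category, and there the previous argument breaks down. The theory must then assign coherent values to all bundles of bordisms, and a bundle of closed manifolds may have no section along which to remove a disc. The problem is to find out when a non-compact theory extends to all bordisms, and what the space of extensions is.

Fix integers $1\leq n\leq d$ and a tangential structure $\theta\colon B\to BO(d)$. Let $\Bord$ be the symmetric monoidal $(\infty,n)$-category whose objects are closed smooth $\theta$-manifolds of dimension $d-n$ and whose $n$-morphisms are $d$-dimensional $\theta$-bordisms. Let $\Bord^+\subset\Bord$ be obtained by keeping only the positive $n$-morphisms. Our main result is the homotopical form of Proposition \ref{strict}.

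\begin{thm}\label{main}
The inclusion $\phi\colon\Bord^+\to\Bord$ is a homotopy epimorphism of symmetric monoidal $(\infty,n)$-categories.
\end{thm}

In other words, for any symmetric monoidal $(\infty,n)$-category $\C D$, the map
$$\phi^*\colon\Map^\otimes(\Bord,\C D)\To\Map^\otimes(\Bord^+,\C D)$$
identifies the moduli space of field theories with a union of components of the moduli space of non-compact ones.

These components can be recognized without any coherence data. A \emph{homotopy unit} for a non-compact theory $Z$ is a morphism $\unit\to Z(S^{d-1})$ which gives the identity, up to homotopy, when we use it to fill the hole of a punctured cylinder $M\times[0,1]$. See Definition \ref{hunit} for the precise notion.

\begin{thm}\label{image}
A non-compact theory $Z\colon\Bord^+\to\C D$ extends to $\Bord$ if and only if it has a homotopy unit. Moreover:
\begin{enumerate}
\item For $n=1$, this holds if and only if the pairing $Z(M^\vee)\otimes Z(M)\to\unit$ defined by the cylinder is perfect for every closed $\theta$-manifold $M$ of dimension $d-1$.
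\item For $n\geq2$, it suffices to check the defining property of a homotopy unit when $M$ is a $(d-1)$-disc, i.e.\ to check that the $0$-handle cancels the $1$-handle.
\end{enumerate}
\end{thm}

We know of the following earlier cases. For $d=1$ and oriented manifolds, the theorems amount to the one-dimensional cobordism hypothesis \cite{Lur,Har1}. For $n=1$ and $\C D$ a Picard $\infty$-groupoid, they amount to the positive boundary theorem of Galatius, Madsen, Tillmann and Weiss \cite[Theorem 6.1]{GMTW}, see also \cite[Theorem 3.1]{GRW} and \cite{Ste2}. For ordinary targets, extension criteria have been obtained from presentations by handles \cite{CGHP}. For $n=d$, the answer is predicted by the cobordism hypothesis together with its non-compact variant, which is sketched in \cite[\S4.2]{Lur} for $d=2$ and conjectured in \cite{Hai} in general. We use neither of them, and they do not apply when $n<d$. As far as we are aware, the problem was open for general targets in each dimension $d\geq2$.

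The idea comes from Muro \cite{Mur}, who showed that the map from the associative operad to the unital associative operad is a homotopy epimorphism. He adjoins a homotopy unit freely, which puts corks on trees, and contracts the result by inserting one more unit. Here the corks are discs in a bordism. Their possible positions form a Ran space, so up to homotopy we only remember which components contain a disc. Inserting one more disc next to each incoming boundary component erases this information as well. We are then left with the uniqueness of units for the little discs operad, which is Lurie's generalization \cite[Theorem 5.4.4.5]{HA} of the associative case. The use of Ran spaces to remove a choice of points is due to Beilinson and Drinfeld \cite{BD}. Homotopy units were first applied to bordisms, in dimension one, by Lurie and Harpaz \cite{Lur,Har1}.

Section \ref{epis} provides two ways of producing homotopy epimorphisms. Section \ref{bord} collects the geometry, and Section \ref{adjoin} explains how to adjoin a homotopy unit. The case of discs is treated in Section \ref{discs}. In Section \ref{transfer} we pass from discs to all bordisms and prove both theorems.

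We use $\infty$-categories as in \cite{HA}, so limits, colimits and fibers are homotopical. We regard the $\infty$-category $\Cat_n$ of $(\infty,n)$-categories as that of categories enriched in $\Cat_{n-1}$, or equivalently of complete Segal objects in $\Cat_{n-1}$ \cite{GH,Hau}. After enlarging the universe, the target $\C D$ may be assumed small.

\section{Homotopy epimorphisms}\label{epis}

\begin{defn}
A morphism $f\colon X\to Y$ in an $\infty$-category is a \emph{homotopy epimorphism} if, for any object $T$, the fibers of $f^*\colon\Map(Y,T)\to\Map(X,T)$ are empty or contractible.
\end{defn}

The first part of the next lemma is the criterion used in \cite[\S2]{Mur}.

\begin{lem}\label{push}
Let $f\colon X\to Y$ be a morphism in an $\infty$-category with push-outs.
\begin{enumerate}
\item $f$ is a homotopy epimorphism if and only if $Y\to Y\cup_XY$ is an equivalence.
\item In that case, $g\colon X\to T$ factors through $f$ if and only if $T\to T\cup_XY$ is an equivalence.
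\item A map of diagrams which is objectwise a homotopy epimorphism is a homotopy epimorphism. Another map factors through it if and only if it does so objectwise.
\end{enumerate}
\end{lem}

\begin{proof}
A map of spaces $K\to L$ has empty or contractible fibers if and only if the projection $K\times_LK\to K$ is an equivalence. This gives (1). In (2), the cobase change $j\colon T\to T\cup_XY$ is a homotopy epimorphism, and $g$ factors through $f$ if and only if $j$ has a retraction $r$. If so, $jrj\simeq j$, and hence $jr\simeq1$. Part (3) follows because push-outs of diagrams are computed objectwise.
\end{proof}

Localizations of $\infty$-categories are homotopy epimorphisms. We will recognize them as follows.

\begin{lem}\label{telescope}
Let $q\colon\C X\to\C Y$ be an essentially surjective functor of small $\infty$-categories. Suppose that each object $x$ of $\C X$ has an endomorphism $e_x$ with $q(e_x)\simeq1$. Assume that each fiber of $\C X(x,x')\to\C Y(qx,qx')$ is equivalent to a non-empty set, on which $f\mapsto fe_x$ induces a constant map. Then $q$ is the localization at the morphisms $e_x$.
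\end{lem}

\begin{proof}
Let $\C X[e^{-1}]$ be this localization. Call a functor from $\C X$ to spaces local if it inverts all the $e_x$. The local functors form a reflective subcategory, and the reflection of $\C X(x,-)$ is $\C X[e^{-1}](x,-)$. Consider the telescope
$$T_x=\colim\Big(\C X(x,-)\xrightarrow{e_x^*}\C X(x,-)\xrightarrow{e_x^*}\cdots\Big).$$
The map $\C X(x,-)\to T_x$ is a local equivalence, since $e_x^*$ is one. A homotopy $q(e_x)\simeq1$ extends $q$ to a map $T_x\to\C Y(qx,q-)$. Each fiber of this map is the telescope of a constant self-map of a non-empty set, so it is contractible. Therefore $T_x\simeq\C Y(qx,q-)$. This functor is local, so it is the reflection of $\C X(x,-)$. Thus $\C X[e^{-1}]\to\C Y$ is fully faithful, and it is essentially surjective by hypothesis.
\end{proof}

\begin{defn}
The only \emph{top hom-category} of an $(\infty,1)$-category is the category itself. For $n>1$, the top hom-categories of an $(\infty,n)$-category $\C C$ are those of all the $\C C(x,y)$.

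For $n=1$, a \emph{top localization} is a localization. For $n>1$, a functor $F\colon\C C\to\C C'$ in $\Cat_n$ is a top localization if it is essentially surjective and each $\C C(x,y)\to\C C'(Fx,Fy)$ is a top localization.
\end{defn}

\begin{lem}\label{top}
A top localization $F\colon\C C\to\C C'$ is a homotopy epimorphism in $\Cat_n$. A functor $G\colon\C C\to\C D$ factors through $F$ if and only if it inverts the $n$-morphisms inverted by $F$. The same holds for symmetric monoidal $(\infty,n)$-categories and functors.
\end{lem}

\begin{proof}
Localizations of $\infty$-categories are closed under coproducts and finite products, hence so are top localizations. We argue by induction on $n$. The case $n=1$ is the universal property of a localization.

For $n>1$, choose a set $S$ of objects of $\C C$ meeting all equivalence classes, and put
$$X_p=\coprod_{x_0,\dots,x_p\in S}\ \prod_{i=1}^p\C C(x_{i-1},x_i),\qquad
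X'_p=\coprod_{x_0,\dots,x_p\in S}\ \prod_{i=1}^p\C C'(Fx_{i-1},Fx_i).$$
These are Segal objects in $\Cat_{n-1}$. Their completions are $\C C$ and $\C C'$, since $F$ is essentially surjective. Functors to $\C D$ are therefore simplicial maps from $X$ or $X'$ to the complete Segal object $\C D_\bullet$. Each $X_p\to X'_p$ is a top localization. If $G$ inverts the $n$-morphisms inverted by $F$, then $X_p\to\C D_p$ inverts the $(n-1)$-morphisms inverted by $X_p\to X'_p$. The claim now follows from the induction hypothesis and Lemma \ref{push} (3).

A symmetric monoidal functor is a map of diagrams indexed by finite pointed sets, whose components are the powers of the underlying functor. So the last statement also follows from Lemma \ref{push} (3).
\end{proof}

\section{Bordism categories}\label{bord}

Given a symmetric monoidal $(\infty,n)$-category $\C C$, we write $\Omega\C C=\C C(\unit,\unit)$. The symmetric monoidal $\infty$-category $\Omega^{n-1}\C C$ acts on each top hom-category of $\C C$ by the tensor product.

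\begin{rem}\label{facts}
We refer to \cite{Lur,CS,SP} for the construction of $\Bord$. We use the following standard features of it.

The objects of a top hom-category $\C M$ are compact $(d-1)$-dimensional $\theta$-manifolds with a fixed boundary. The space $\C M(M,N)$ is the moduli space of $\theta$-bordisms from $M$ to $N$ which are trivial along that boundary. It is the disjoint union, over diffeomorphism classes of bordisms $W$, of the homotopy orbits of $\operatorname{Diff}_\partial(W)$ acting on the space of $\theta$-structures on $W$ relative to the boundary. All compositions are given by gluing.

The top hom-category $\Cob=\Omega^{n-1}\Bord$ is the one with empty fixed boundary, and it acts on $\C M$ by disjoint union. Its objects have duals, with evaluation $\ev_M\colon M^\vee\sqcup M\to\varnothing$ given by the cylinder.
\end{rem}

Positive bordisms are closed under gluing in all directions and under disjoint union. Invertible bordisms are positive: a component missing the incoming boundary would persist after precomposing with the inverse, and a cylinder has no such component. Hence $\Bord^+$ is a well-defined symmetric monoidal subcategory, which contains all $k$-morphisms for $k<n$. We denote its top hom-categories by $\C M^+\subset\C M$, and in particular $\Cob^+=\Omega^{n-1}\Bord^+$.

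Let $\Mfd$ be the symmetric monoidal $\infty$-category of compact $d$-dimensional $\theta$-manifolds, possibly with boundary. A point of its mapping space $\Emb(V,V')$ is a \emph{$\theta$-embedding}, i.e.\ an embedding of $V$ in the interior of $V'$ with a homotopy between the two resulting $\theta$-structures on $V$. The next lemma is well known, compare \cite{BSZ}.

\begin{lem}\label{slice}
There is a symmetric monoidal equivalence $\Mfd\simeq\Cob_{\varnothing/}$ which takes $V$ to the bordism $V\colon\varnothing\to\partial V$ and an embedding to its complement.
\end{lem}

\begin{proof}
Let $X_p$ be the moduli space of compact $\theta$-manifolds $V_p$ with a chain $V_0\subset\dots\subset V_p$ of compact codimension $0$ submanifolds, each contained in the interior of the next. Forgetting members of the chain makes $X$ a semi-simplicial space, and disjoint union makes it a commutative monoid. Cutting along the $\partial V_i$ identifies $X$ with a Segal space for $\Cob_{\varnothing/}$, with the degeneracies forgotten.

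Taking images of composable embeddings defines a monoidal map from the semi-simplicial nerve of $\Mfd$ to $X$, which hits all objects. On mapping spaces, it goes from $\Emb(V,V')$ to the fiber over $V'$ of the gluing map
$$\Cob(\partial V,\partial V')\To\Cob(\varnothing,\partial V').$$
By the isotopy extension theorem, the space of embeddings of $V$ in the interior of $V'$ is a disjoint union of homogeneous spaces for $\operatorname{Diff}_\partial(V')$, and the stabilizers are the diffeomorphism groups of the complements. A $\theta$-structure on $V'$ which is prescribed on $V$ is the same as one on the complement. Hence our map is an equivalence on mapping spaces. It takes the embedding that shrinks a collar to a cylinder, so it preserves identities up to homotopy. A semi-simplicial map with this property comes from an essentially unique functor \cite{Har2}.
\end{proof}

In particular, we have a symmetric monoidal functor $\partial\colon\Mfd\to\Cob$ and a monoidal transformation $\varnothing\to\partial$.

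\begin{lem}\label{fiber}
Let $W\colon M\to N$ be a morphism in a top hom-category $\C M$ of $\Bord$. The fiber over $W$ of the map $\C M(\partial V\sqcup M,N)\to\C M(M,N)$ which glues in $V$ is $\Emb(V,W)$, naturally in $V\in\Mfd$.
\end{lem}

\begin{proof}
Let $L$ be the closed $\theta$-manifold obtained by gluing $N$ to the reverse of $M$ along their common boundary. The cylinder on $L$ can be read as a morphism $L\sqcup M\to N$. Composing with it defines a map $\Cob(X,L)\to\C M(X\sqcup M,N)$, natural in $X\in\Cob$. This is an equivalence because, after smoothing corners, both sides are the moduli space of $\theta$-bordisms from $X$ to $L$. The fiber in question is therefore the space of maps from $V$ to $W$ in $\Cob_{\varnothing/}$, and Lemma \ref{slice} applies.
\end{proof}

Let $\Disc\subset\Mfd$ be the full subcategory of finite disjoint unions of $\theta$-discs. Let $\Disc^+\subset\Disc$ consist of all objects and of the embeddings which are surjective on components. The complement of such an embedding is positive, so $\partial$ restricts to a symmetric monoidal functor
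$$\partial\colon\Disc^+\To\Cob^+.$$

\begin{defn}\label{hunit}
A \emph{homotopy unit} for a symmetric monoidal functor $Z\colon\Bord^+\to\C D$ is a choice of a morphism $v_D\colon\unit\to Z(\partial D)$ in $\Omega^{n-1}\C D$ for each $\theta$-disc $D$, subject to the following condition. Let $M$ be an object of a top hom-category, and let $P\colon\partial D\sqcup M\to M$ be the complement of a $\theta$-embedding of $D$ in $M\times[0,1]$. Then the composite
\begin{equation}\label{cancel}
Z(M)\xrightarrow{v_D\otimes1}Z(\partial D)\otimes Z(M)\xrightarrow{Z(P)}Z(M)
\end{equation}
must be homotopic to the identity. The homotopies are not part of the data.
\end{defn}

If $Z$ extends to $\Bord$, then the values of the extension on the discs $D\colon\varnothing\to\partial D$ form a homotopy unit.

We close this section by computing the space of all ways of placing discs in a manifold $W$ of $\Mfd$,
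$$K(W)=\colim_{U\in(\Disc^+)^{\op}}\Emb(U,W).$$
The result is a form of the contractibility of the Ran space, and the last step of the proof is the argument of \cite[3.4.1]{BD}.

\begin{lem}\label{ran}
Recording which components meet $U$ defines an equivalence from $K(W)$ to the set of subsets of $\pi_0W$.
\end{lem}

\begin{proof}
The space $K(W)$ is the classifying space of the $\infty$-category whose objects are the $\theta$-embeddings $U\to W$ and whose morphisms lie in $\Disc^+$. This category splits according to the set $T\subset\pi_0W$ of components which meet $U$. If $W$ is in $\Disc$, then each summand has a final object, the union of the components in $T$. This proves the lemma in that case.

In general, the presheaf $\Emb(-,W)$ on $\Disc$ is the colimit of the representable presheaves mapping to it. Therefore
$$K(W)\simeq\colim_{V\in\Disc_{/W}}K(V)\simeq\colim_{V\in\Disc_{/W}}\{\text{subsets of }\pi_0V\}.$$
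This is the factorization homology, over the interior of $W$, of the commutative monoid $E$ of subsets of a point under union. For a commutative monoid, factorization homology is the tensor $W\otimes E$ in commutative monoids \cite[Proposition 5.1]{AF}. This tensor is the realization of the simplicial set whose $p$-simplices are the finite sets of singular $p$-simplices of $W$. It takes disjoint unions to products, so we may assume that $W$ is connected. We must then show that the part $R$ formed by the non-empty finite sets is contractible.

The space $R$ is connected, because $W$ is. Union is an associative, commutative and idempotent product on $R$. Fix a vertex $x$ and $k\geq1$, and let $\varphi$ be the endomorphism of $\pi_k(R,x)$ induced by union with $x$. The product induces $(a,b)\mapsto\varphi(a)\varphi(b)$ on $\pi_k(R,x)$. Idempotency gives $a=\varphi(a)\varphi(a)$, and associativity gives $\varphi\varphi=\varphi$. Applying $\varphi$ to the first equation, we get $\varphi(a)=\varphi(a)\varphi(a)$. Hence $\varphi(a)=1$ and $a=1$.
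\end{proof}

\section{Adjoining a homotopy unit}\label{adjoin}

Let $\partial\colon\C U\to\C A$ be a symmetric monoidal functor between small symmetric monoidal $\infty$-categories. In this section we freely add to $\C A$ a monoidal transformation from the constant functor $\unit$ to $\partial$. For $\partial\colon\Disc^+\to\Cob^+$, this is a coherently idempotent element of the sphere. It will become a unit in Section \ref{transfer}, when we make it act invertibly.

\begin{lem}\label{free}
There is a symmetric monoidal functor $\C A\to\C A[u]$, and a monoidal transformation $u\colon\unit\to\partial$ of functors $\C U\to\C A[u]$, with the following properties.
\begin{enumerate}
\item The space of extensions to $\C A[u]$ of a symmetric monoidal functor $Z\colon\C A\to\C B$ is the space of monoidal transformations $\unit\to Z\partial$.
\item Let $\C M$ be a small $\infty$-category with an action of $\C A$, and put $\C M[u]=\C A[u]\otimes_{\C A}\C M$. Then $\C M\to\C M[u]$ is essentially surjective, and precomposition with $u$ gives equivalences
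$$\colim_{U\in\C U^{\op}}\C M(\partial U\otimes M,N)\simeq\C M[u](M,N).$$
\end{enumerate}
\end{lem}

\begin{proof}
Let $\C P(\C A)$ be the $\infty$-category of functors from $\C A$ to spaces, with Day convolution. The Yoneda embedding $y\colon\C A^{\op}\to\C P(\C A)$ is symmetric monoidal. So is the colimit functor $\Fun(\C U^{\op},\C P(\C A))\to\C P(\C A)$, and the commutative algebras in its source are the lax symmetric monoidal functors \cite{Gla}. Hence $A=\colim y\partial$ is a commutative algebra, and algebra maps $A\to A'$ are the same as monoidal transformations from $y\partial$ to the constant functor $A'$. The image of $A$ under $Z_!\colon\C P(\C A)\to\C P(\C B)$ has the same description, with $yZ\partial$ in place of $y\partial$.

Define $\C A[u]^{\op}$ as the full subcategory of $\Mod_A(\C P(\C A))$ spanned by the modules $A\otimes y(a)$. It is closed under tensor products. The functors corepresented by these modules are the evaluations at the objects $a$, which preserve colimits and jointly detect equivalences. Therefore $\C P(\C A[u])\simeq\Mod_A(\C P(\C A))$.

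Extensions of $Z$ to $\C A[u]$ thus correspond to colimit preserving symmetric monoidal functors $\Mod_A(\C P(\C A))\to\C P(\C B)$ extending $Z_!$. These correspond to algebra maps $Z_!A\to\unit$ by \cite[\S4.8.5]{HA}, hence to monoidal transformations $yZ\partial\to\unit$. Since $y$ is contravariant and fully faithful, we obtain (1). The universal transformation $u$ is given by the canonical maps $y(\partial U)\to A$.

The functor $\C M\to\C M[u]$ is essentially surjective because $\C A\to\C A[u]$ is. The construction $\C P$, with values in presentable $\infty$-categories, preserves colimits and takes products to tensor products. By \cite[Theorem 4.8.4.6]{HA},
$$\C P(\C M[u])\simeq\Mod_A(\C P(\C A))\otimes_{\C P(\C A)}\C P(\C M)\simeq\Mod_A(\C P(\C M)),$$
and $M$ goes to the free module $A\otimes y(M)$. So $\C M[u](M,N)$ is the value at $N$ of $A\otimes y(M)=\colim_Uy(\partial U\otimes M)$. This proves (2).
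\end{proof}

The same construction can be carried out at the top level of a higher category.

\begin{lem}\label{freen}
Let $\C C$ be a symmetric monoidal $(\infty,n)$-category with $\Omega^{n-1}\C C=\C A$. There is a symmetric monoidal functor $\C C\to\C C[u]$ with the following properties.
\begin{enumerate}
\item The space of extensions to $\C C[u]$ of a symmetric monoidal functor $Z\colon\C C\to\C D$ is the space of monoidal transformations $\unit\to Z\partial$ in $\Omega^{n-1}\C D$.
\item The functor $\C C\to\C C[u]$ and the functors it induces on iterated hom-categories, down to the top ones, are essentially surjective. On a top hom-category $\C M$ it induces $\C M\to\C M[u]$.
\end{enumerate}
\end{lem}

\begin{proof}
On symmetric monoidal categories, $\Omega$ has a left adjoint $\mathbf B$, which builds a category with one object \cite[\S6.3]{GH}. Define $\C C[u]$ as the push-out of
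$$\mathbf B^{n-1}\C A[u]\longleftarrow\mathbf B^{n-1}\C A\To\C C.$$
Then (1) follows from Lemma \ref{free} (1).

This push-out is a relative tensor product. It is the case $\C X=\C C$ of the realization of the bar construction
$$[p]\longmapsto\mathbf B^{n-1}\C A[u]\times(\mathbf B^{n-1}\C A)^p\times\C X,$$
which makes sense for any $(\infty,n)$-category $\C X$ with an action of $\mathbf B^{n-1}\C A$. We prove (2) for all such $\C X$ by induction on $n$. For $n=1$ it is contained in Lemma \ref{free}.

Let $n>1$. The constant simplicial object $\C X$ maps to the bar construction, and this map is essentially surjective in each degree. We may therefore regard the bar construction as a simplicial diagram of enriched categories with a fixed space of objects, that of $\C X$. Enriched categories with fixed objects are algebras over an operad, so the realization is obtained by realizing the hom-objects and then completing \cite{GH}. Completion is fully faithful and essentially surjective. The hom-objects from $x$ to $x'$ form the bar construction for the action of $\mathbf B^{n-2}\C A$ on $\C X(x,x')$, to which the induction hypothesis applies.
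\end{proof}

\section{Main theorem for discs}\label{discs}

Let $\C B$ be a symmetric monoidal $\infty$-category and $R\colon\Disc^+\to\C B$ a symmetric monoidal functor. Its value on a $\theta$-disc $D$ is a non-unital algebra over the little $d$-discs operad $E_d$. A \emph{quasi-unit} of $R(D)$ is a morphism $\unit\to R(D)$ which is a two-sided unit in the homotopy category of $\C B$. Any two quasi-units are homotopic.

The following result is due to Lurie, up to passing to families. Its uniqueness part for framed intervals corresponds to Muro's theorem.

\begin{thm}\label{disc}
If each $R(D)$ has a quasi-unit, then the space of monoidal transformations $u\colon\unit\to R$ such that each $u_D$ is a quasi-unit is contractible.
\end{thm}

\begin{proof}
The category $\Disc^+$ is the symmetric monoidal envelope of the operad of little $\theta$-discs without its nullary operations. This operad is the colimit of a family, indexed by the space $B$ of $\theta$-discs, of operads equivalent to the non-unital $E_d$. See \cite[\S\S2.3.4 and 5.4.2]{HA} and \cite{HKK}. So the $\infty$-category of symmetric monoidal functors $\Disc^+\to\C B$ is a limit over $B$ of $\infty$-categories of non-unital $E_d$-algebras. The space in the statement is accordingly the limit, over $D\in B$, of the spaces $Q_D$ of those non-unital algebra maps $\unit\to R(D)$ which are quasi-units.

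By \cite[Theorem 5.4.4.5]{HA}, for $d\geq1$ the forgetful functor is an equivalence from unital $E_d$-algebras to the $\infty$-category of non-unital $E_d$-algebras admitting a quasi-unit, with the maps that preserve quasi-units. Hence $R(D)$ underlies a unital algebra, and $Q_D$ is the space of unital maps from $\unit$ to it. As $\unit$ is the initial unital algebra, each $Q_D$ is contractible, and so is their limit.
\end{proof}

\begin{rem}
For $d\geq2$, Muro's argument can be repeated in this setting. Apply Lemma \ref{free} to $\Disc^+\to\Disc$. This adjoins a homotopy unit $u$ in the presence of the strict one, which defines a retraction $\Disc[u]\to\Disc$. The fiber over an embedding $U\to V$ is the value of $K$ on its complement. By Lemma \ref{ran}, this is the set of subsets of $\pi_0V$. Let $e_V$ be the lift of the identity given by the whole of $\pi_0V$. Postcomposition with $e_V$ is constant on fibers. Lemma \ref{telescope}, applied to the opposite categories, shows that $\Disc\to\Disc[u][e^{-1}]$ is an equivalence. This is the counterpart of the weak equivalence $\mathtt{uAss}\to\mathtt{u}_\infty\mathtt{uA}$ in \cite{Mur}.
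\end{rem}

\begin{lem}\label{quasi}
If $v$ is a homotopy unit for $Z\colon\Bord^+\to\C D$, then $v_D$ is a quasi-unit of $Z(\partial D)$ for each $\theta$-disc $D$.
\end{lem}

\begin{proof}
The product of $Z(\partial D)$ is the value of $Z$ on the complement of two little discs in $D$. Either of them is isotopic to the identity of $D$, so its complement is a cylinder on $\partial D$, from which the other one has been removed. Hence left and right multiplication by $v_D$ are both of the form \eqref{cancel}, with $M=\partial D$.
\end{proof}

\section{Transference}\label{transfer}

We apply Lemma \ref{freen} to $\partial\colon\Disc^+\to\Cob^+$. The transformation $\varnothing\to\partial$ in $\Cob$ determines a factorization of $\phi$,
$$\Bord^+\To\Bord^+[u]\stackrel{q}\To\Bord.$$
For each object $M$ of a top hom-category, choose a union of discs $U_M\subset M\times[0,1]$ with one disc in the interior of each component, all at different heights. Let $P_M\colon\partial U_M\sqcup M\to M$ be the complement, and define
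$$e_M=P_M\circ(u_{U_M}\sqcup1_M)\colon M\To M$$
in $\Bord^+[u]$. The theorems in the introduction will follow from Theorem \ref{disc} and the following presentation of $\Bord$.

\begin{thm}\label{presentation}
The functor $q$ is a top localization. On each top hom-category, it is the localization at the morphisms $e_M$.
\end{thm}

\begin{proof}
The subcategory $\Bord^+$ contains all $k$-morphisms of $\Bord$ for $k<n$. By Lemma \ref{freen} (2), it is therefore enough to show that
$$q\colon\C M^+[u]\To\C M$$
is the localization at the $e_M$, for each top hom-category $\C M$ of $\Bord$. We check the hypotheses of Lemma \ref{telescope}. This functor is essentially surjective. The morphism $q(e_M)$ is a punctured cylinder with its discs glued back, so it is homotopic to the identity.

By Lemma \ref{free} (2), the effect of $q$ on mapping spaces is the gluing map
$$\colim_{U\in(\Disc^+)^{\op}}\C M^+(\partial U\sqcup M,N)\To\C M(M,N).$$
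Fix $W\colon M\to N$. Colimits of spaces commute with taking fibers, so we first consider a single $U$. The space $\C M^+(\partial U\sqcup M,N)$ is a union of components of $\C M(\partial U\sqcup M,N)$. By Lemma \ref{fiber}, its fiber over $W$ is the subspace of $\Emb(U,W)$ where the complement of $U$ is positive. A component of this complement either meets $\partial U$, or is a component of $W$ containing no disc. So the complement is positive if and only if $U$ meets each component of $W$ which misses $M$. Passing to the colimit, Lemma \ref{ran} identifies the fiber of $q$ over $W$ with the non-empty set
\begin{equation}\label{marks}
\{\,T\subset\pi_0W\;;\;T\text{ contains all components which miss }M\,\}.
\end{equation}

Let $f$ in this fiber be represented by $U\subset W$, with complement $W'$. Since $u$ is monoidal,
$$fe_M\simeq W'\circ(1_{\partial U}\sqcup P_M)\circ(u_{U\sqcup U_M}\sqcup1_M).$$
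Hence $fe_M$ is represented by $U\sqcup U_M$, where $U_M$ lies in a collar of $M$. The components of $W$ which meet $M$ contain a disc of $U_M$, and the others contain a disc of $U$. Thus $fe_M$ is the element $T=\pi_0W$ of \eqref{marks}, whatever $f$ is.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $Z\colon\Bord^+\to\C D$ be a symmetric monoidal functor and let $F_Z$ be the fiber of $\phi^*$ over it. By Theorem \ref{presentation} and Lemmas \ref{top} and \ref{freen} (1), $F_Z$ is the space of those monoidal transformations $u\colon\unit\to Z\partial$ for which all the morphisms
\begin{equation}\label{action}
Z(P_M)\circ(u_{U_M}\otimes1)\colon Z(M)\To Z(M)
\end{equation}
are invertible. If $u$ is a point of $F_Z$, then $u_D$ is the value on $D$ of the corresponding extension. So the $u_D$ form a homotopy unit, and they are quasi-units by Lemma \ref{quasi}. Hence, if $F_Z$ is not empty, it is a non-empty union of components of the contractible space of Theorem \ref{disc} for $R=Z\partial$.
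\end{proof}

\begin{proof}[Proof of Theorem \ref{image}]
We have seen that an extension provides a homotopy unit. Conversely, let $v$ be a homotopy unit. By Lemma \ref{quasi} and Theorem \ref{disc}, there is a monoidal transformation $u\colon\unit\to Z\partial$ whose components $u_D$ are quasi-units. Then $u_D\simeq v_D$, by uniqueness of quasi-units. The discs of $U_M$ lie at different heights, so \eqref{action} is a composite of morphisms of the form \eqref{cancel}. It is therefore invertible, and $u$ is a point of $F_Z$.

We turn to (1). If $Z$ extends, then it preserves dualities, so all pairings $Z(\ev_M)$ are perfect. Assume conversely that they are perfect. Let $D\colon\varnothing\to S$ be a $\theta$-disc. Its transpose $D^t\colon S^\vee\to\varnothing$ is positive, and we define $v_D\colon\unit\to Z(S)$ by
$$Z(\ev_S)\circ(1\otimes v_D)\simeq Z(D^t).$$
Let $P\colon S\sqcup M\to M$ be as in Definition \ref{hunit}, and let $P^t\colon M^\vee\sqcup M\to S^\vee$ be its transpose. It is positive, since each component of the punctured cylinder meets one of the two ends. Up to permuting factors, we have
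$$\ev_M\circ(1\sqcup P)\simeq\ev_S\circ(P^t\sqcup1),\qquad D^t\circ P^t\simeq\ev_M.$$
These relations hold in $\Cob$ and only involve positive bordisms, so they hold in $\Cob^+$. If $c$ denotes the composite \eqref{cancel}, they give
$$Z(\ev_M)\circ(1\otimes c)\simeq Z(\ev_S)\circ(Z(P^t)\otimes v_D)\simeq Z(D^t)\circ Z(P^t)\simeq Z(\ev_M).$$
Since $Z(\ev_M)$ is perfect, $c\simeq1$. So $v$ is a homotopy unit.

For (2), let $n\geq2$ and consider a $\theta$-embedding of $D$ in $M\times[0,1]$, where $M\colon X\to Y$ is an $(n-1)$-morphism. After an isotopy, $D$ lies in $\Delta\times[0,1]$ for a $(d-1)$-disc $\Delta$ in the interior of $M$. Now $M$ is the composite of $\Delta\sqcup1_X\colon X\to\partial\Delta\sqcup X$ with the complement of $\Delta$. Accordingly, the morphism \eqref{cancel} for $M$ is obtained from the one for $\Delta$ by tensoring and whiskering. If the latter is homotopic to the identity, so is the former.
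\end{proof}

\begin{rem}
Let $n=1$. In a Picard $\infty$-groupoid all pairings are perfect, so $\phi^*$ is an equivalence for such targets. The classifying spaces of $\Cob^+$ and $\Cob$ are group-like, because of the morphisms $\ev_M$. It follows that $\phi$ induces an equivalence between them. This recovers the positive boundary theorem \cite{GMTW,GRW}, for all $d\geq1$ and without parametrized surgery.
\end{rem}

\begin{rem}
The diffeomorphism groups cannot be left out of Theorem \ref{main}. For oriented manifolds and $d=1$, $\Cob^+$ is an ordinary category, freely generated by two objects and a pairing between them. Its inclusion in the homotopy category $\operatorname{Ho}\Cob$ is an ordinary epimorphism, by Proposition \ref{strict}. If it were a homotopy epimorphism, it would induce an equivalence of classifying spaces, since a homotopy epimorphism of connective spectra has trivial cofiber. But the classifying space of $\Cob^+$ is the infinite loop space of the sphere spectrum, while that of $\operatorname{Ho}\Cob$ has non-trivial rational homotopy in positive degrees \cite{Ste1}.
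\end{rem}

\begin{rem}
Consider oriented surfaces, $n=1$, and the derived $\infty$-category of a field $\Bbbk$ as target. Then Theorems \ref{main} and \ref{image} say that a non-compact theory extends, in an essentially unique way, if and only if $H_*Z(S^1)$ has finite total dimension and its pairing is non-degenerate. It is equivalent to ask that the pair of pants product on $H_*Z(S^1)$ have a unit.

The theories of \cite{Cos} are twisted by a power of the determinant line. A twisted theory is a lift of a fixed symmetric monoidal functor $\Cob\to\mathbf B\operatorname{Pic}(\Bbbk)$ to the quotient of the derived category by the action of its Picard groupoid. Applying our theorems to both targets, we get the same criterion in terms of the pairing. For Hochschild chains, this pairing should be the Mukai pairing, which is perfect for smooth and proper algebras \cite{Shk}. We do not verify that identification here.
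\end{rem}

\end{document}
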